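\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{MainThm}{Theorem}
\newtheorem{MainCoro}[MainThm]{Corollary}
\newtheorem*{conj}{Geometric fibration conjecture}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbf B}
\newcommand{\D}{\mathbf D}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\diam}{\operatorname{diam}}

\title[Cohomological invariants and geometric fibrations]{Cohomological invariants and the geometric fibration conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the geometric fibration conjecture, according to which every compact quotient of a reductive homogeneous space is fibered by translates of a maximal compact subspace. The counterexamples are quotients of the group manifolds $\PU(2,1)$ and $\PU(3,1)$. They remain counterexamples in every finite cover, and some of them are deformations of standard quotients.

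A compact quotient of $\PU(n,1)$ is described by a representation of a uniform lattice, and we locate the failure by means of the pull-back of the K\"ahler form, which is a deformation invariant. The conjecture holds when the square of this class is non-zero. It can fail both when the class vanishes and when only its square does.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $G/H$ be a reductive homogeneous space, and let $K$ be a maximal compact subgroup of $G$ such that $K_H=K\cap H$ is maximal compact in $H$. A \emph{compact quotient} of $G/H$ is the quotient by a discrete subgroup of $G$ acting properly discontinuously and cocompactly. The following description of compact quotients was proposed by Tholozan in 2015 \cite[\S 8]{Tho15}. We give it as formulated in \cite{KMT}.

\begin{conj}
If a torsion-free subgroup of $G$ acts properly discontinuously and cocompactly on $G/H$, then it is the fundamental group of a closed aspherical manifold $M$, and there is a smooth equivariant fiber bundle $G/H\to\widetilde M$ whose fibers are translates of $K/K_H$.
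\end{conj}

We study this conjecture for one family of symmetric spaces. From now on, $n\geq 2$ and $\B$ is the complex hyperbolic $n$-space, with sectional curvature in $[-4,-1]$ and K\"ahler form $\omega$. We write $G=\PU(n,1)$, we let $K$ be the stabilizer of a point of $\B$, and we denote by $X_G$ the group $G$ seen as the symmetric space $(G\times G)/\Delta(G)$. Given a torsion-free uniform lattice $\Gamma\subset G$ and $\rho\in\Hom(\Gamma,G)$, the group
\[\Gamma_\rho=\{(\gamma,\rho(\gamma)),\ \gamma\in\Gamma\}\]
acts on $X_G$ by $g\mapsto\gamma g\rho(\gamma)^{-1}$. Up to switching the factors, every torsion-free group with compact quotient has this form \cite{Kas08}. The quotient is \emph{standard} when $\rho(\Gamma)$ is relatively compact.

We call \emph{geometric fibration} of $X_G$ a continuous, locally trivial fibration onto a topological manifold whose fibers have the form $g_1Kg_2^{-1}$. It is \emph{invariant} under a group if this group permutes its fibers.

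\subsection{Main results}

Our first theorem contradicts the conjecture, even if one gives up smoothness and allows finite covers.

\begin{MainThm}\label{t:counter}
Let $n=2$ or $3$. There exist a torsion-free uniform lattice $\Gamma\subset\PU(n,1)$ and a smooth path $(\rho_t)_{t\in[0,1]}$ in $\Hom(\Gamma,\PU(n,1))$ such that:
\begin{enumerate}
\item for all $t$, the group $\Gamma_{\rho_t}$ acts freely, properly discontinuously and cocompactly on $X_G$;
\item the image of $\rho_0$ is finite;
\item no geometric fibration of $X_G$ is invariant under a finite index subgroup of $\Gamma_{\rho_1}$.
\end{enumerate}
\end{MainThm}

\begin{MainCoro}\label{c:false}
The geometric fibration conjecture is false. Moreover, there is a counterexample which is diffeomorphic to a standard quotient and has the same volume.
\end{MainCoro}

\subsubsection{The role of cohomological invariants}

Our next two theorems use the principle at the heart of \cite{Tho23}: the pull-back of an invariant form by an equivariant map has a cohomology class that depends neither on the map nor on small deformations of the representation. For $\PU(n,1)$, the classes obtained from $\B$ are the powers of the Chern--Weil class
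\[\rho^*\omega\in H^2(\Gamma\backslash\B,\R)~.\]
Since any equivariant map computes them, they constrain the harmonic one. This settles the conjecture positively on a union of connected components of $\Hom(\Gamma,G)$.

\begin{MainThm}\label{t:criterion}
Let $n\geq2$, let $\Gamma\subset\PU(n,1)$ be a torsion-free uniform lattice, and assume that a connected component of $\Hom(\Gamma,\PU(n,1))$ contains a representation $\rho'$ with $(\rho'^*\omega)^2\neq0$. Then, for every $\rho$ in this component such that $\Gamma_\rho$ acts properly discontinuously on $X_G$, there is a smooth $\Gamma_\rho$-invariant geometric fibration $X_G\to\B$.
\end{MainThm}

Counterexamples must therefore satisfy $(\rho^*\omega)^2=0$, as do representations that factor through a curve. Those of Theorem~\ref{t:counter} have $\rho^*\omega=0$. Our last result shows that the square cannot be removed from Theorem~\ref{t:criterion}.

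\begin{MainThm}\label{t:exotic}
Let $n=2$ or $3$ and let $N\geq1$. There exist a torsion-free uniform lattice $\Gamma\subset\PU(n,1)$ and $N$ representations of $\Gamma$ into $\PU(n,1)$ whose classes $\rho^*\omega$ are non-zero and pairwise distinct, and each of which defines a compact quotient of $X_G$ with no geometric fibration in any finite cover. They lie in $N$ distinct connected components of $\Hom(\Gamma,\PU(n,1))$, none of which contains a representation with relatively compact image.
\end{MainThm}

\subsection{Earlier results}

\subsubsection{Evidence for the conjecture}

The conjecture holds for standard quotients. Gu\'eritaud and Kassel \cite{GK} proved it for the group manifolds $\SO(n,1)$, and their theorem was the model for the general statement. It also holds for $\SO(2n,2)/\mathrm U(n,1)$, by the combination of \cite{BM}, \cite{MST} and \cite{KT}. Several of its consequences have been established in general: the volume formula of \cite{Tho15}, the sharpness of cocompact actions \cite{KT}, and the fiber-homotopical triviality of the normal sphere bundle of $K/K_H$ \cite{KMT}. We know of no earlier counterexample. The recent proof that $\mathbf H^{4,2}$ has no compact quotient \cite{H42} refutes a different conjecture discussed in \cite{KMT}, namely that local geometric fibrations guarantee the existence of compact quotients.

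\subsubsection{Domination and contraction}

For groups of rank one, properness of $\Gamma_\rho$ amounts to a comparison of lengths at large scale \cite{Kas08,GGKW}. A geometric fibration corresponds instead to an equivariant map that decreases all distances \cite{Sal,GK}. In real hyperbolic space, Gu\'eritaud and Kassel pass from the first condition to the second with an equivariant Kirszbraun--Valentine theorem. They also show by examples that the optimal Lipschitz constant may exceed the asymptotic one when both are less than $1$. The underlying phenomenon, that a Lipschitz map defined on three points need not extend to a fourth when the source is more negatively curved than the target, is classical (see \cite{LS} for the curvature hypotheses under which extension holds).

Our observation is that in $\B$ this phenomenon occurs at the critical constant $1$, because complex lines have curvature $-4$ and real planes have curvature $-1$. The work consists in making it equivariant under a uniform lattice.

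\subsubsection{Tools}

Reflection groups have already been used to construct non-standard quotients of $\SO(n,1)$, for instance in \cite{LL}, and enlarging a right-angled polygon is a device of Scott \cite{Sco}. Our lattices are those of Deligne and Mostow \cite{DM}, and the maps onto curves that we use belong to the class of forgetful maps studied by Deraux \cite{Der}. Theorem~\ref{t:criterion} is a short application of the theorems of Siu and Corlette on harmonic maps.

\subsection{Scope of the counterexamples}

The hypothesis $n\leq3$ is needed only for Proposition~\ref{p:retraction}, which retracts a ball quotient onto a totally geodesic curve. We do not know whether the conjecture fails for $\PU(n,1)$ with $n\geq4$, or for a homogeneous space of a simple group. Our groups are fundamental groups of closed aspherical manifolds, so it is the second half of the conjecture that fails.

\subsection{Structure of the paper}

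Section~\ref{s:background} translates properness and geometric fibrations into metric properties of $\rho$. Section~\ref{s:criterion} proves Theorem~\ref{t:criterion}. Section~\ref{s:reflection} contains the main construction, carried out for reflection groups of the hyperbolic plane. In Section~\ref{s:lattices} we transfer it to complex hyperbolic lattices and prove the remaining statements.

\section{Compact quotients of $\PU(n,1)$}\label{s:background}

In this section and the next, $\Gamma$ is a torsion-free uniform lattice in $G$ and $\rho$ belongs to $\Hom(\Gamma,G)$. A map $f:\B\to\B$ is \emph{equivariant} if $f\circ\gamma=\rho(\gamma)\circ f$ for all $\gamma\in\Gamma$.

\subsection{Domination}

\begin{defi}
The representation $\rho$ is \emph{dominated} if there are $x_0\in\B$, $\lambda<1$ and $A\geq0$ such that
\[d(x_0,\rho(\gamma)x_0)\leq\lambda\,d(x_0,\gamma x_0)+A\quad\text{for all }\gamma\in\Gamma~.\]
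\end{defi}

Changing a base point on either side only changes $A$. The next lemma is well known \cite{GGKW}, and we include its short proof.

\begin{lem}\label{l:proper}
If $\rho$ is dominated, then $\Gamma_\rho$ acts freely, properly discontinuously and cocompactly on $X_G$.
\end{lem}

\begin{proof}
If $g$ and $\gamma g\rho(\gamma)^{-1}$ lie in a given compact set, then $d(x_0,\gamma x_0)-d(x_0,\rho(\gamma)x_0)$ is bounded, which leaves finitely many possibilities for $\gamma$. The action is thus properly discontinuous. It is free because $\Gamma$ is torsion-free.

Let $r$ be such that every point of $\B$ is within distance $r$ of $\Gamma x_0$. Fix $g\in G$ and set
\[\delta(\gamma)=d(\gamma x_0,g\rho(\gamma)x_0)=d(x_0,\gamma^{-1}g\rho(\gamma)x_0)~.\]
Given $\gamma$, choose $\gamma'$ such that $d(\gamma'x_0,g\rho(\gamma)x_0)\leq r$. Then
\[\delta(\gamma')\leq r+d(\rho(\gamma)x_0,\rho(\gamma')x_0)\leq r+\lambda(\delta(\gamma)+r)+A~.\]
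By iteration, $\delta$ takes a value at most $1+(2r+A)/(1-\lambda)$. This bound is independent of $g$, so the action is cocompact.
\end{proof}

\subsection{Geometric fibrations}

The sets $g_1Kg_2^{-1}$ are exactly the sets
\[F(x,y)=\{g\in G\mid gy=x\}~,\qquad(x,y)\in\B\times\B~.\]
Note that $F(x,y)F(x,y)^{-1}$ is the stabilizer of $x$, which contains the geodesic symmetry at $x$ and fixes no other point. Hence an inclusion $F(x,y)\subset F(x',y')$ forces $(x,y)=(x',y')$. The element $(\gamma,\rho(\gamma))$ sends $F(x,y)$ to $F(\gamma x,\rho(\gamma)y)$. Since $G$ is transitive on pairs of points at a given distance, we have
\begin{equation}\label{e:meet}
F(x,y)\cap F(x',y')\neq\emptyset\iff d(x,x')=d(y,y')~.
\end{equation}

\begin{prop}\label{p:contraction}
Assume that $\rho$ is dominated and that $X_G$ has a $\Gamma_\rho$-invariant geometric fibration. Then there is an equivariant map $f:\B\to\B$ such that
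\[d(f(x),f(x'))<d(x,x')\quad\text{for all }x\neq x'~.\]
\end{prop}

\begin{proof}
The base $Z$ of the fibration is a connected manifold of dimension $\dim G-\dim K=2n$, on which $\Gamma$ acts cocompactly by Lemma~\ref{l:proper}. Write $F(x(z),y(z))$ for the fiber over $z\in Z$.

Let us check that $x$ and $y$ are continuous. If $z_k\to z$, the fibers over the $z_k$ stay in a compact set. So do the symmetries at the points $x(z_k)$, hence the sequences $x(z_k)$ and $y(z_k)$ are bounded. Let $(x',y')$ be a limit point. By local triviality, each element of the fiber over $z$ is a limit of elements of the fibers over the $z_k$. Thus $F(x(z),y(z))\subset F(x',y')$, and $(x',y')=(x(z),y(z))$.

By \eqref{e:meet}, the continuous function
\[(z,z')\mapsto d(x(z),x(z'))-d(y(z),y(z'))\]
does not vanish outside the diagonal of $Z\times Z$. The complement of the diagonal is connected, and the function is positive at $(z,\gamma z)$ for large $\gamma$, by domination. It is therefore positive on the whole complement.

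In particular, $x:Z\to\B$ is injective, so its image is open by invariance of domain. This image is the $\Gamma$-orbit of a compact set, so it is also closed. Hence $x$ is bijective, and $f=y\circ x^{-1}$ has the required properties.
\end{proof}

\subsection{The pull-back of the K\"ahler form}

Smooth equivariant maps $f:\B\to\B$ exist and are all equivariantly homotopic. The form $f^*\omega$ descends to $\Gamma\backslash\B$, and by Stokes' formula its class $\rho^*\omega$ does not depend on $f$. Its periods may also be computed with a locally Lipschitz equivariant map, by approximation. We use the following two consequences of the main theorem of \cite{Tho23}. The first is also a classical instance of Chern--Weil theory.

\begin{theo}[Tholozan]\label{t:rigidity}
The class $\rho^*\omega$ is constant on the connected components of $\Hom(\Gamma,G)$. The volume of a closed manifold locally modelled on $X_G$ is constant under continuous deformations of the structure.
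\end{theo}

If $\rho(\Gamma)$ is relatively compact, one can take $f$ constant, so $\rho^*\omega=0$.

\section{A cohomological criterion}\label{s:criterion}

We prove Theorem~\ref{t:criterion}. By Theorem~\ref{t:rigidity}, we may assume that $\Gamma_\rho$ acts properly discontinuously and that $(\rho^*\omega)^2\neq0$.

\subsection{A holomorphic equivariant map}

We rely on the following classical statement. The existence part is in \cite{Cor,Lab}. The second part is Siu's theorem \cite{Siu}, used for equivariant maps as in \cite{Cor}.

\begin{theo}[Corlette, Labourie, Siu]\label{t:harmonic}
If $\rho(\Gamma)$ fixes no point of $\partial\B$, there is a harmonic equivariant map $f:\B\to\B$. If $df$ has real rank at least $4$ at some point, then $f$ is holomorphic or antiholomorphic.
\end{theo}

Suppose that $\rho(\Gamma)$ fixed a point of $\partial\B$, and let $\beta$ be a Busemann function at that point. Then $d^c\beta$ would be $\rho(\Gamma)$-invariant. Since $dd^c\beta$ is a non-zero constant multiple of $\omega$, we would get $\rho^*\omega=0$, contrary to our assumption.

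So there is a harmonic equivariant map $f$. The form $f^*\omega^2$ represents a non-zero class, hence $df$ has rank at least $4$ somewhere. Thus $f$ is holomorphic or antiholomorphic.

\subsection{Construction of the fibration}

By the Schwarz lemma, $\Vert df\Vert\leq1$. Moreover, if $df$ preserves the norm of a non-zero vector, then $f$ is isometric on the complex line tangent to this vector.

Assume that this happens. There is then a geodesic $(x_t)_{t\in\R}$ on which $f$ is isometric, and an element $g\in G$ such that $gf(x_t)=x_t$ for all $t$. Choose $\gamma_t\in\Gamma$ such that $\gamma_t^{-1}x_t$ stays in a compact set. The element $\gamma_t^{-1}g\rho(\gamma_t)$ sends $f(\gamma_t^{-1}x_t)$ to $\gamma_t^{-1}x_t$, so it stays in a compact set, while $\gamma_t$ goes to infinity. This contradicts properness.

Hence $\Vert df\Vert<1$ everywhere, and $\sup\Vert df\Vert<1$ by cocompactness. We conclude as in \cite{GK}. The manifold
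\[\{(x,g)\in\B\times G\mid gf(x)=x\}\]
is a smooth bundle over $\B$ with fibers $F(x,f(x))$. Its projection to $G$ is bijective, because each $g\circ f$ has a unique fixed point. It is a diffeomorphism by the implicit function theorem, because $1$ is not an eigenvalue of $d(g\circ f)$ at that point. This gives the desired fibration and proves Theorem~\ref{t:criterion}. \qed

\section{Representations of right-angled reflection groups}\label{s:reflection}

Let $\D$ be the hyperbolic plane \emph{of curvature $-4$}. We construct representations of reflection groups of $\D$ into $\Isom(\B)$ which shrink distances at large scale but admit no distance-decreasing equivariant map.

\subsection{Three walls}

Let $W$ be the group generated by the reflections in the sides of a triangle of $\D$ with angles $\pi/4$. Eight copies of this triangle around a vertex form a regular right-angled octagon $P_0$. The reflections in its sides generate a finite index subgroup of $W$ and a tiling of $\D$. We call \emph{wall} a complete geodesic made of edges of this tiling.

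Let $o$ be the center of $P_0$ and $R$ its inradius. We have
\[\cosh2R=\frac{\cos(\pi/4)}{\sin(\pi/8)}=\sqrt{2+\sqrt2}~.\]
Draw three rays from $o$, orthogonal to sides of $P_0$, with mutual angles
\[\theta_{12}=\theta_{13}=3\pi/4~,\qquad\theta_{23}=\pi/2~.\]
The $i$-th ray crosses a tile $P_i$ adjacent to $P_0$, and leaves it orthogonally through a wall $\ell_i$, at distance $a=3R$ from $o$. Set
\[c=\cosh2a=(5+4\sqrt2)\sqrt{2+\sqrt2}>19~,\qquad\sigma_{ij}=\sin(\theta_{ij}/2)\in[1/\sqrt2,1)~.\]
Since $c\,\sigma_{ij}>1$, the walls $\ell_i$ bound three half-planes not containing $o$ whose closures in $\D\cup\partial\D$ are disjoint. The trigonometry of Lambert quadrilaterals, in curvature $-4$, gives
\begin{equation}\label{e:source}
\cosh d(\ell_i,\ell_j)=c\,\sigma_{ij}\qquad(i\neq j)~.
\end{equation}

Let $U$ be the closed convex region bounded by $\ell_1,\ell_2,\ell_3$. It contains arbitrarily large discs. A polygon is \emph{admissible} if it is a compact convex union of tiles, contained in $U$ and containing $P_0,\dots,P_3$. The union of these four tiles is an example.

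\begin{lem}\label{l:hull}
Every compact subset of $U$ lies in an admissible polygon.
\end{lem}

\begin{proof}
Let $C$ be a closed disc centered at $o$ that contains this subset and the tiles $P_0,\dots,P_3$. Every ray from $o$ crosses infinitely many walls, and only finitely many walls meet $C$. So every point of $\partial\D$ has a neighbourhood cut out by a wall disjoint from $C$. Cover $\partial\D$ by finitely many such neighbourhoods, and remove the corresponding open half-planes from $U$.
\end{proof}

An admissible polygon $P$ is right-angled. The group $W_P$ generated by the reflections in its sides has finite index in $W$ and has $P$ as a fundamental domain. Its defining relations say that the generators are involutions and that adjacent sides give commuting generators. The three sides of $P$ contained in the $\ell_i$ are called \emph{special}. They are pairwise non-adjacent, and we denote the corresponding reflections by $s_1,s_2,s_3$.

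\subsection{The configuration in $\B$}

\subsubsection{An octagon in a complex line}

Write $\C^{n,1}=\C^2\oplus\C^{n-1}$, with Hermitian form $-2\,\mathrm{Im}(x_1\bar x_2)+|w|^2$. The first factor defines a complex line of $\B$, which the coordinate $z=x_1/x_2$ identifies with the upper half-plane. Let $Q$ be a right-angled octagon in this line, with sides $e_j$, $j\in\Z/8$.

The reflection in $e_j$ has the form $z\mapsto M_j\cdot\bar z$, where $M_j$ is a real matrix with $M_j^2=1$ and $\det M_j=-1$. The formula
\[\kappa_j(x,w)=(M_j\bar x,\ \mathrm i^{\,j}\bar w)~,\qquad\mathrm i=\sqrt{-1}~,\]
defines an antiholomorphic isometric involution of $\B$ that fixes $e_j$ pointwise. Since $e_j$ and $e_{j+1}$ are orthogonal, $M_j$ and $M_{j+1}$ anticommute. So do the maps $w\mapsto\mathrm i^{\,j}\bar w$ and $w\mapsto\mathrm i^{\,j+1}\bar w$. Hence $\kappa_j$ and $\kappa_{j+1}$ commute as isometries of $\B$.

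\subsubsection{Three points in a real plane}

Let $q$ be the midpoint of $e_0$. The fixed set of $\kappa_0$ is a totally geodesic real hyperbolic space \emph{of curvature $-1$}. Choose unit vectors $u_1,u_2,u_3$ tangent to it at $q$, with mutual angles $\theta_{ij}$. They are coplanar, and
\begin{equation}\label{e:balance}
c_1u_1+c_2u_2+c_3u_3=0~,\qquad(c_1,c_2,c_3)=(\sqrt2,1,1)~.
\end{equation}
For $b\geq0$, let $m_i=\exp_q(bu_i)$, and let $\tau_i$ be the composition of $\kappa_0$ with the geodesic symmetry at $m_i$. This is an antiholomorphic involution that fixes $m_i$ and commutes with $\kappa_0$. It acts on the geodesic tangent to $u_i$ as the reflection about $m_i$.

The law of cosines in curvature $-1$ gives
\begin{equation}\label{e:target}
\cosh d(m_i,m_j)=1+(\cosh2b-1)\,\sigma_{ij}^2\qquad(i\neq j)~.
\end{equation}
The whole construction rests on the comparison of \eqref{e:source} with \eqref{e:target}.

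\begin{lem}\label{l:gap}
There exist $b_1>a$ and $\lambda\in[\frac12,1)$ such that
\[d(m_i,m_j)\leq\lambda\,d(\ell_i,\ell_j)\quad\text{for all $i,j$ and all }b\in[0,b_1]~.\]
\end{lem}

\begin{proof}
For $b=a$ and $i\neq j$, we have
\[\cosh d(\ell_i,\ell_j)-\cosh d(m_i,m_j)=(1-\sigma_{ij})(c\,\sigma_{ij}-1-\sigma_{ij})>0~.\]
It remains to note that $d(m_i,m_j)$ is a continuous increasing function of $b$.
\end{proof}

We fix $b_1$ and $\lambda$, and set $r_0=b_1+\diam Q$.

\subsection{The representations}

Let $P$ be an admissible polygon and $h:\partial P\to\partial Q$ a continuous map. A side of $P$ is \emph{active} if $h$ is not identically equal to $q$ on it. It is \emph{passive} if it is neither active nor special.

\begin{defi}\label{d:labelling}
The map $h$ is a \emph{labelling} if:
\begin{enumerate}
\item each side of $P$ is sent into a side of $Q$;
\item $d(h(x),h(x'))\leq\frac14d(x,x')$ for all $x,x'\in\partial P$, where the distance on the right is that of $\D$;
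\item every active side is at distance at least $4r_0$ from $\ell_1\cup\ell_2\cup\ell_3$.
\end{enumerate}
\end{defi}

The constant map $q$ is a labelling of every admissible polygon. This is the only labelling needed for Theorem~\ref{t:counter}. The following lemma serves for Theorem~\ref{t:exotic}.

\begin{lem}\label{l:labelling}
For every $N$, there is an admissible polygon with labellings of degrees $1,\dots,N$.
\end{lem}

\begin{proof}
For $1\leq k\leq N$, fix a Lipschitz map $g_k:S^1\to\partial Q$ of degree $k$, equal to $q$ on a given half-circle $I$. By letting it pause at each vertex, we arrange that every short enough arc is sent into a single side.

Given a large $T$, choose a disc of radius $T+a$ in $U$, with center $o'$, and an admissible polygon $P$ containing it (Lemma~\ref{l:hull}). Note that $d(o,o')\geq T$. Let $\alpha:\D\setminus\{o'\}\to S^1$ be the angular coordinate around $o'$, normalized so that $\alpha(o)$ is the midpoint of $I$. If $x$ and $x'$ are at distance at least $T$ from $o'$ and are seen under an angle $\vartheta$, then
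\[\sinh d(x,x')\geq\sinh(2T)\sin(\vartheta/2)~.\]
It follows that $\alpha$ is $\frac{\pi}{2T}$-Lipschitz on the set of such points. Moreover, each side of $P$ and each $\ell_i$ is seen from $o'$ under an angle that tends to $0$ as $T\to\infty$.

For large $T$, the maps $g_k\circ\alpha|_{\partial P}$ thus satisfy (1) and (2). Since $\ell_i$ passes at distance $a$ from $o$, the arc $\alpha(\ell_i)$ is close to the midpoint of $I$. On the other hand, the image under $\alpha$ of an active side is a short arc not contained in $I$. The angular distance between the two is at least $\pi/4$, so their distance in $\D$ is at least $T/2$. This gives (3).
\end{proof}

Given a labelling $h$ and $b\in[0,b_1]$, we define
\[\psi=\psi_{h,b}:W_P\to\Isom(\B)\]
as follows. We set $\psi(s_i)=\tau_i$. For every other side, we choose $j$ such that $h$ sends this side into $e_j$, and we send its reflection to $\kappa_j$. Passive sides thus go to $\kappa_0$.

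The relations of $W_P$ are satisfied. Indeed, two adjacent non-special sides are sent into sides of $Q$ that meet, so the corresponding $\kappa_j$ commute. A side adjacent to a special side is passive by (3), and $\kappa_0$ commutes with $\tau_i$. Since all the generators go to antiholomorphic isometries, $\psi$ sends the orientation-preserving elements of $W_P$ into $G$.

\subsection{Large scale estimate}

\begin{prop}\label{p:domination}
For all $b\in[0,b_1]$ and $w\in W_P$, we have
\[d(q,\psi(w)q)\leq\lambda\,d(o,wo)+2r_0+1~.\]
\end{prop}

\begin{proof}
Join $o$ to $wo$ by a path of length at most $d(o,wo)+1$ which avoids the vertices of the tiling by copies of $P$ and crosses its edges transversally. It visits tiles $P$, $t_1P$, \dots, $t_1\cdots t_pP$, where the $t_k$ are generators and $w=t_1\cdots t_p$. The $k$-th crossing point is $t_1\cdots t_{k-1}x_k=t_1\cdots t_kx_k$, for some $x_k$ on the side associated to $t_k$. Hence
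\begin{equation}\label{e:billiard}
\sum_{k<p}d(x_k,x_{k+1})\leq d(o,wo)+1~.
\end{equation}
Let $y_k$ be any fixed point of $\psi(t_k)$. The triangle inequality along the points $\psi(t_1\cdots t_{k-1})y_k=\psi(t_1\cdots t_k)y_k$ gives
\begin{equation}\label{e:chain}
d(q,\psi(w)q)\leq d(q,y_1)+\sum_{k<p}d(y_k,y_{k+1})+d(y_p,q)~.
\end{equation}

Call an index \emph{marked} if its side is special or active. If the last marked index not exceeding $k$ corresponds to $\ell_i$, take $y_k=m_i$. Otherwise, including when there is no such index, take $y_k=h(x_k)$. In all cases $\psi(t_k)$ fixes $y_k$, because $\kappa_0$ fixes $q$ and the three points $m_i$.

Let $k<k'$ be consecutive marked indices, and set
\[L=\sum_{k\leq l<k'}d(x_l,x_{l+1})\geq d(x_k,x_{k'})~,\qquad S=\sum_{k\leq l<k'}d(y_l,y_{l+1})~.\]
There are three cases.
\begin{itemize}
\item If the two sides are special, say in $\ell_i$ and $\ell_j$, then $S=d(m_i,m_j)\leq\lambda L$ by Lemma~\ref{l:gap}.
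\item If they are both active, then $S\leq L/4$ by (2).
\item If one is special and the other active, then $S\leq L/4+r_0\leq L/2$ by (2) and (3).
\end{itemize}
Thus $S\leq\lambda L$ in every case. The terms of \eqref{e:chain} that precede the first marked index add up to at most $r_0$, and so do those that follow the last one. We conclude by \eqref{e:billiard}.
\end{proof}

\subsection{The obstruction}

We now bound from below a weighted length that can be computed from any equivariant map. Its first variation cancels by summation over a finite graph, which is a discrete form of the Stokes argument defining $\rho^*\omega$, and its remainder is non-negative by convexity.

\begin{prop}\label{p:obstruction}
Let $b>0$, let $\Lambda$ be a finite index subgroup of $W_P$, and let $f:\D\to\B$ be any map such that $f\circ w=\psi(w)\circ f$ for all $w\in\Lambda$. Then there exist $w\in W_P$ and $i\in\{1,2,3\}$ such that
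\[d\big(f(wo),f(ws_io)\big)\geq2b~.\]
In particular, if $b\geq a$, then $f$ does not strictly decrease distances.
\end{prop}

\begin{proof}
For $v,v'\in T_q\B$, the function
\[t\mapsto d\big(\exp_q(tv),\tau_i\exp_q(tv')\big)\]
is convex, since $\B$ is non-positively curved. Its value at $0$ is $2b$. The segment from $q$ to $\tau_iq$ starts in the direction $u_i$, and $\tau_i$ reverses it. By the first variation formula, the derivative at $0$ is therefore $-\langle v,u_i\rangle-\langle v',u_i\rangle$. Hence
\begin{equation}\label{e:convex}
d(\exp_qv,\tau_i\exp_qv')\geq2b-\langle v+v',u_i\rangle~.
\end{equation}

For $w\in W_P$, write $\psi(w)^{-1}f(wo)=\exp_q(v_w)$. The vector $v_w$ depends only on the class of $w$ in the finite set $J=\Lambda\backslash W_P$. By \eqref{e:convex},
\[d\big(f(wo),f(ws_io)\big)=d(\exp_qv_w,\tau_i\exp_qv_{ws_i})\geq2b-\langle v_w+v_{ws_i},u_i\rangle~.\]
Multiply by $c_i$ and sum over $i$ and over $w\in J$. Since right multiplication by $s_i$ permutes $J$, the scalar products add up to
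\[2\Big\langle\sum_{w\in J}v_w,\ \sum_ic_iu_i\Big\rangle~,\]
which is zero by \eqref{e:balance}. A weighted average of the distances $d(f(wo),f(ws_io))$ is thus at least $2b$. The last assertion follows because $d(wo,ws_io)=2a$.
\end{proof}

\subsection{The K\"ahler class}

\begin{prop}\label{p:toledo}
Let $\Lambda\subset W_P$ be a torsion-free orientation-preserving subgroup of finite index. Then
\[\int_{\Lambda\backslash\D}\psi^*\omega=[W_P:\Lambda]\cdot\deg(h)\int_Q\omega~.\]
\end{prop}

\begin{proof}
Modify $h$ so that it equals $m_i$ on the $i$-th special side and runs along the segment $[q,m_i]$ on short arcs of the two adjacent passive sides. The resulting Lipschitz loop sends each side of $P$ into the fixed set of the corresponding involution. Any Lipschitz extension to $P$ therefore extends to a $\psi$-equivariant map $f:\D\to\B$.

The form $\omega$ is exact on $\B$, and each added segment is traversed once in each direction. By Stokes' formula, $\int_Pf^*\omega=\deg(h)\int_Q\omega$. Each generator of $W_P$ reverses the orientation of $\D$, and its image reverses the sign of $\omega$. All the copies of $P$ thus give the same contribution.
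\end{proof}

\section{Complex hyperbolic lattices}\label{s:lattices}

\subsection{The Deligne--Mostow uniformization}

Let $\mu_1,\dots,\mu_{n+3}\in(0,1)$ have sum $2$. Assume that no subfamily has sum $1$, and that $k_{ij}=(1-\mu_i-\mu_j)^{-1}$ is an integer whenever $i\neq j$ and $\mu_i+\mu_j<1$. A configuration $(z_1,\dots,z_{n+3})$ of points of $\mathbb P^1$ is \emph{stable} if any set of coinciding points has total weight less than $1$. Stable configurations modulo $\mathrm{PGL}(2,\C)$ form a compact complex manifold $\mathcal M_\mu$. We use the following result of \cite{DM}. See also \cite{Thu} for the description of the strata.

\begin{theo}[Deligne--Mostow]\label{t:DM}
There exist a uniform lattice $\Gamma_\mu\subset\PU(n,1)$ and a holomorphic map $u:\B\to\mathcal M_\mu$ identifying $\mathcal M_\mu$ with $\Gamma_\mu\backslash\B$. This map is ramified with order $k_{ij}$ along the divisor $\{z_i=z_j\}$, and unramified away from these divisors.

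Let $I$ be a set of indices of total weight less than $1$. The irreducible components of the preimage of the locus where the $z_i$, $i\in I$, coincide are totally geodesic sub-balls. On each of them, $u$ restricts to the analogous uniformization for the system obtained by merging these weights.
\end{theo}

\subsection{A retraction onto a complex line}

Let $\Delta$ be the orientation-preserving subgroup of $W$.

\begin{prop}\label{p:retraction}
Let $n=2$ or $3$. There exist a uniform lattice $\Gamma_0\subset G$, a homomorphism $\phi:\Gamma_0\to\Delta$, a $\phi$-equivariant $1$-Lipschitz map $p:\B\to\D$, and a complex line $E\subset\B$ such that:
\begin{itemize}
\item the stabilizer of $E$ in $\Gamma_0$ acts cocompactly on $E$;
\item $p$ restricts to a holomorphic isometry from $E$ onto $\D$.
\end{itemize}
\end{prop}

\begin{proof}
Take
\[\mu=\tfrac18(3,3,3,3,4)\ \text{ if }n=2~,\qquad\mu=\tfrac18(3,3,3,3,3,1)\ \text{ if }n=3~.\]
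No subfamily has sum $1$, and the $k_{ij}$ belong to $\{2,4,8\}$, with $k_{ij}=4$ for $i,j\leq4$. Set $\Gamma_0=\Gamma_\mu$.

In a stable configuration, no three of $z_1,\dots,z_4$ coincide, since their weight would be $9/8$. The cross-ratio of these four points is thus a holomorphic map $\chi:\mathcal M_\mu\to\mathbb P^1$. Its fibers over $0$, $1$ and $\infty$ are the reduced divisors $\{z_i=z_j\}\cup\{z_k=z_l\}$, where $\{i,j,k,l\}=\{1,2,3,4\}$. Hence $\chi\circ u$ takes these three values with multiplicity $4$ along every component of their preimages.

Let $\nu:\D\to\Delta\backslash\D=\mathbb P^1$ be the quotient map, ramified with order $4$ over $0$, $1$ and $\infty$. A holomorphic function whose divisor is divisible by $4$ is locally a fourth power, so $\chi\circ u$ lifts locally through $\nu$. As $\chi\circ u$ is not constant, two lifts over a connected open set differ by a unique element of $\Delta$. Since $\B$ is simply connected, there is a global lift $p:\B\to\D$, and it is equivariant under a homomorphism $\phi:\Gamma_0\to\Delta$. The Schwarz lemma shows that $p$ is $1$-Lipschitz, because both spaces have holomorphic sectional curvature $-4$.

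Consider now the locus $\{z_4=\dots=z_{n+3}\}$, where the colliding points have total weight $7/8$. It is the curve $\mathcal M_{\mu'}$ for $\mu'=\frac18(3,3,3,7)$, and $\chi$ maps it isomorphically onto $\mathbb P^1$. Let $E$ be an irreducible component of its preimage in $\B$. These components form a locally finite $\Gamma_0$-invariant family, so the stabilizer of $E$ acts cocompactly on $E$.

By Theorem~\ref{t:DM}, $E$ is a complex line and $\chi\circ u|_E$ is the uniformization of $\mathbb P^1$ with ramification of order $4$ over $0$, $1$ and $\infty$. The same is true of $\nu$. The lift $p|_E$ is therefore a biholomorphism onto $\D$, hence an isometry.
\end{proof}

\subsection{Conclusion of the proofs}

Let $P$ be an admissible polygon. By Selberg's lemma, we can choose a torsion-free subgroup $\Gamma$ of finite index in $\phi^{-1}(W_P)$. It is a uniform lattice in $G$. For a labelling $h$ and $b\in[0,b_1]$, set
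\[\rho_{h,b}=\psi_{h,b}\circ\phi:\Gamma\to G~.\]

\begin{prop}\label{p:final}
For all $b\in[0,b_1]$, the representation $\rho_{h,b}$ is dominated, with constants independent of $b$. For $b\in[a,b_1]$, no geometric fibration of $X_G$ is invariant under a finite index subgroup of $\Gamma_{\rho_{h,b}}$.
\end{prop}

\begin{proof}
Choose $x_0\in\B$ with $p(x_0)=o$. Since $p$ is equivariant and $1$-Lipschitz, Proposition~\ref{p:domination} gives
\[d(q,\rho_{h,b}(\gamma)q)\leq\lambda\,d(o,\phi(\gamma)o)+2r_0+1\leq\lambda\,d(x_0,\gamma x_0)+2r_0+1~.\]
This proves the first assertion.

Let $b\geq a$, and suppose that a geometric fibration is invariant under a finite index subgroup $\Gamma'$ of $\Gamma$. The restriction of $\rho_{h,b}$ to $\Gamma'$ is dominated, so Proposition~\ref{p:contraction} provides a $\Gamma'$-equivariant map $f:\B\to\B$ that strictly decreases distances.

The stabilizer $\Sigma'$ of $E$ in $\Gamma'$ acts cocompactly on $E$. Hence $\Lambda=\phi(\Sigma')$ acts cocompactly on $\D$, and has finite index in $W_P$. The map
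\[f\circ(p|_E)^{-1}:\D\to\B\]
is equivariant under $\psi_{h,b}|_\Lambda$ and strictly decreases distances. This contradicts Proposition~\ref{p:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:counter}]
Take $P=P_0\cup\dots\cup P_3$, let $h$ be the constant labelling, and set $\rho_t=\rho_{h,tb_1}$. Assertions (1) and (3) follow from Proposition~\ref{p:final} and Lemma~\ref{l:proper}. For $t=0$, the image lies in the group of order $4$ generated by $\kappa_0$ and the symmetry at $q$, which gives (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:false}]
The first assertion is immediate from Theorem~\ref{t:counter}. The domination constants of $\rho_t$ are uniform in $t$, so the proof of Lemma~\ref{l:proper} shows that $\Gamma$ acts freely, properly and cocompactly on $X_G\times[0,1]$. The quotient has a proper submersion onto $[0,1]$. By Ehresmann's theorem, the manifolds $\Gamma_{\rho_t}\backslash X_G$ thus form a smooth family of $X_G$-structures on a single closed manifold. Their volume is constant by Theorem~\ref{t:rigidity}.
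\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exotic}]
Choose $P$ with labellings $h_1,\dots,h_N$ of degrees $1,\dots,N$, as in Lemma~\ref{l:labelling}. By Proposition~\ref{p:final} and Lemma~\ref{l:proper}, each $\rho_k=\rho_{h_k,b_1}$ defines a compact quotient with no geometric fibration in any finite cover.

Let $\Sigma$ be the stabilizer of $E$ in $\Gamma$. It acts freely on $E$, and $p$ identifies the closed curve $\Sigma\backslash E$ with $\phi(\Sigma)\backslash\D$. By Proposition~\ref{p:toledo},
\[\int_{\Sigma\backslash E}\rho_k^*\omega=k\,[W_P:\phi(\Sigma)]\int_Q\omega~.\]
The classes $\rho_k^*\omega$ are therefore non-zero and pairwise distinct. The assertions on connected components follow from Theorem~\ref{t:rigidity}.
\end{proof}

\end{document}
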